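\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\tab}{\mathsf{tab}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\title{The complexity of approximate (coarse) correlated equilibrium for normal-form games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
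\maketitle

\begin{abstract}
Multiplicative weights reaches an approximate coarse correlated equilibrium of an $n$-action game in $O(\log n)$ iterations. We show that, with three or more players, no efficient algorithm improves on this by more than a polynomial.

Assuming the exponential time hypothesis for $\PPAD$, there are absolute constants $\eps,c>0$ such that polynomial-time learning dynamics, even centralized ones, need more than $(\log n)^c$ iterations to reach an $\eps$-approximate coarse correlated equilibrium of a three-player normal-form game. At constant accuracy, it was open whether a constant number of iterations suffices. The result settles the constant-accuracy case of a question of Anagnostides, Kalavasis, Sandholm and Zampetakis \cite{AKSZ24}, which was left open by Chen, Daskalakis, Farina, Golowich and Platanos \cite{CDFGP26}. It also shows that the known dynamics for correlated equilibria of normal-form and Bayesian games cannot be made independent of $n$.
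\end{abstract}

\section{Introduction}

How long must players learn before their play resembles an equilibrium? If all players have small external regret, their average play is an approximate \emph{coarse correlated equilibrium} (CCE). If they have small swap regret, it is an approximate \emph{correlated equilibrium} (CE). With $n$ actions per player, multiplicative weights reaches an $\eps$-CCE in $O(\log(n)/\eps^2)$ iterations \cite{LW94}, and the algorithms of \cite{PR24b,DDFG24} reach an $\eps$-CE in $(\log(n)/\eps)^{O(1/\eps)}$ iterations. Against an adversary, some dependence on $\log n$ is unavoidable. When the players face each other, this argument is not available, since they could play a Nash equilibrium from the first round. A lower bound for arbitrary dynamics must therefore be computational.

Such bounds are known for Markov games \cite{FGK23} and for extensive-form games \cite{AKSZ24,PR24a}. The strongest of the latter two, due to Peng and Rubinstein \cite{PR24a}, is $2^{\log^{1-o(1)}N}$ iterations for three-player games with $N$ nodes. These results are proved by showing that it is hard to find a CCE of \emph{low rank}, that is, a mixture of few product distributions. The authors of \cite{AKSZ24} asked what happens in the normal form. Recently, \cite{CDFGP26} proved hardness for three players when $\eps$ vanishes with $n$, namely for $\eps\le\exp(-\log^{\Omega(1)}n)$. They also showed that for two players, rank $O(1/\eps)$ can be achieved in polynomial time. For three players and constant $\eps$, they left open whether constant rank is achievable.

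\paragraph{A lower bound on (poly-time) external regret in normal-form games}
We prove that the rank must grow polynomially in $\log n$.

\begin{theorem}\label{thm:main}
Assume the exponential time hypothesis (ETH) for $\PPAD$. There is an absolute constant $\eps>0$ with the following property. For every $\gamma\in(0,1/2)$ there is $c>0$ such that no algorithm running in time $n^{(\log n)^{1/2-\gamma}}$ finds an $\eps$-CCE of rank at most $(\log n)^c$ in every three-player, $n$-action normal-form game.

In particular, no polynomial-time learning dynamics are guaranteed to reach an $\eps$-CCE of such a game within $(\log n)^c$ iterations.
\end{theorem}

The theorem is tight in three respects.
\begin{itemize}
\item The number of iterations is within a polynomial of the bound for multiplicative weights.
\item The number of players cannot be reduced to two, by the algorithm of \cite{CDFGP26}.
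\item The time bound can be no more than quasipolynomial, since an $\eps$-Nash equilibrium can be found in time $n^{O(\log n)}$ \cite{LMM03}.
\end{itemize}
The theorem holds for constant-sum games and for mixtures with arbitrary weights. It does not use the PCP-for-$\PPAD$ conjecture. Our constants $\eps$ and $c$ are very small, and we do not determine the best exponent $c$.

\paragraph{Consequences for swap regret and Bayesian games}
Every $\eps$-CE is an $\eps$-CCE, and a normal-form game is a Bayesian game with one type per player. The dynamics of \cite{PR24a} reach an $\eps$-CE of a Bayesian game in $(\log(n)/\eps^2)^{O(1/\eps)}$ iterations, regardless of the number of types. Theorem~\ref{thm:main} shows that the remaining dependence on $n$ is necessary. Thus, under the hypothesis, for small constant $\eps$ and any fixed number of at least three players, efficient dynamics need $(\log n)^{\Theta(1)}$ iterations, for both CCE and CE, in both normal-form and Bayesian games. Our reduction is deterministic, so the lower bound covers randomized dynamics if the hypothesis is assumed for randomized algorithms.

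\subsection{A brief overview of our approach}

\paragraph{Previous approach}
The reductions of \cite{FGK23,AKSZ24,PR24a} repeat a hard game $O(\log T)$ times in public, so that a deviating player can infer which of the $T$ product distributions is being played. They add a third player, the \emph{Kibitzer} of \cite{BCI10}, who suggests deviations and collects their gains. This makes the game zero-sum and neutralizes threats.

A pure strategy of the repeated game is longer than the hard instance. Its normal form is therefore so large that polynomial time suffices to solve the instance by brute force. In \cite{CDFGP26}, an action instead describes a single transcript. Independent transcripts rarely fit together, which is why the accuracy there must vanish.

\paragraph{Our approach}
We let an action describe an entire strategy, using fewer bits than the hard instance. Such a strategy can react to only a few of the possible observations. Two players might then correlate through messages that the third has no room to decode. Giving everyone more room does not help, because the two can use it as well. We get around this with four ideas.

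\begin{description}
\item[Labels] Our hard two-player game has actions consisting of a constant number of long strings, called labels. Its payoffs depend on the labels only through which of them are equal.

\item[Publishing only matches] A label becomes public only when two players name it. Since the players are independent in each component of the mixture, only $T^{O(1)}$ histories are likely, however large their strategies are. A lookup table of that size suffices for a deviation.

\item[Probing at a random scale] A failure to match also carries information, and can create new correlation between two players. The third player can prevent this by naming the labels that they are likely to name. For that she needs a list longer than theirs by a constant factor. We let nature choose at random how much of each list counts. Any given label then escapes her at only one scale. As a result, her opponents are nearly independent in most rounds, conditioned on what she has seen.

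\item[Compressing labels] We encode a label as a trivariate polynomial, and a player supplies only its restriction to one plane. Equality is tested on the line where two planes meet. This shortens a label from about $s$ bits to about $s^{2/3}$, and has polynomially small error even against dishonest players.
\end{description}
Section~\ref{sec:label} carries out the first three steps and Section~\ref{sec:normal} the last.

\subsection{Related work}

\paragraph{Decentralized learning in games}
Self-play allows much better dependence on $\eps$ than adversarial learning \cite{SALS15,DFG21,ALM26}, but these bounds all grow polylogarithmically with $n$. For the specific algorithms of multiplicative weights and its optimistic variant, \cite{AKSZ24} proved a conditional lower bound of $2^{(\log\log n)^{1/2-o(1)}}$ iterations at constant accuracy. Theorem~\ref{thm:main} improves this bound and extends it to all efficient algorithms.

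\paragraph{Lower bounds for games}
Finding a Nash equilibrium is $\PPAD$-complete \cite{DGP09,CDT09}. Rubinstein \cite{Rub16} proved quasipolynomial hardness at constant accuracy under ETH for $\PPAD$, which is the rank-one case of our problem. For larger rank in the normal form, \cite{AKS25} proved hardness under welfare constraints and lower bounds for the sum-of-squares hierarchy. The closest work is \cite{CDFGP26}, discussed above. Correlated equilibria of polytope games were recently shown to be $\PPAD$-hard at high accuracy \cite{ADF26}.

\paragraph{Earlier techniques that we use}
Besides repetition and the Kibitzer, we rely on several known ideas. Our gadget is a discrete version of the path with a counterflow of \cite{HPV89}. Measuring progress by mutual information is in the spirit of correlation rounding \cite{BRS11}. The compression follows the plan of \cite{AIM14,BPR16,Rub16}, in which independent players reveal small overlapping parts of an encoded object. From \cite{Rub16} we also take the idea of making the steps of \textsc{End-of-Line} local, which we do by reversible computation \cite{Ben73}. We use the plane-versus-plane test of \cite{RS97}, the one-message sum-check protocol of \cite{AW09}, and a hide-and-seek gadget in the style of \cite{Alt94}. We prove all the versions that we need.

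\section{Preliminary}

\paragraph{Notation} Logarithms are natural, and $[n]=\{1,\dots,n\}$. We write $\TV$, $\KL$ and $I$ for total variation distance, relative entropy and mutual information. Payoff functions are extended to distributions by taking expectations.

\subsection{Normal-form game}

A three-player normal-form game is given by explicit payoff tables $U_1,U_2,U_3:[n]^3\to[0,1]$.

\begin{definition}[Coarse correlated equilibrium]
A distribution $\mu$ on $[n]^3$ is an \emph{$\eps$-CCE} if $U_i(a,\mu_{-i})\le U_i(\mu)+\eps$ for every player $i$ and action $a$. Here $\mu_{-i}$ is the joint law of the other two players' actions.
\end{definition}

\begin{definition}[Rank]
A distribution has \emph{rank at most $T$} if it is written as $\mu=\sum_{t\in[T]}\omega_t\, p_1^{t}\otimes p_2^{t}\otimes p_3^{t}$, where $\omega$ is a probability vector and each $p_i^t$ is a mixed strategy. An algorithm must output this representation.
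\end{definition}

In learning dynamics, each iteration produces one mixed strategy per player. Any weighted average of $T$ iterations therefore has rank at most $T$.

\subsection{Useful tools}

\paragraph{The complexity of \textsc{End-of-Line}}
An instance consists of Boolean circuits $\mathsf S,\mathsf P:\{0,1\}^\ell\to\{0,1\}^\ell$. There is an edge $u\to v$ when $u\ne v$, $\mathsf S(u)=v$ and $\mathsf P(v)=u$. The string $0^\ell$ has an outgoing edge and no incoming edge. The task is to find another string that has exactly one of the two. The size $s$ of the instance is its number of gates, including inputs. ETH for $\PPAD$ \cite{BPR16} asserts that the problem requires time $2^{\tilde\Omega(s)}$. We use only that it cannot be solved in time $2^{O(s^{\beta})}$ for any constant $\beta<1$.

\paragraph{Revealing a function of two variables}
The next fact is proved in Appendix~\ref{app}. A \emph{rectangle} is a product set.

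\begin{fact}\label{fact:rect}
Let $(X,Y)\sim P$ take finitely many values, let $Q$ be the product of the marginals of $P$, and let $Z=f(X,Y)$. For each $z$ in the range of $f$, let $R_z$ be a rectangle containing $f^{-1}(z)$. Put
\[
\gamma=\sum_z Q(R_z)-1,\qquad \Delta=I(X;Y)-I(X;Y\mid Z).
\]
Then $\Delta+\gamma\ge0$ and $\TV(f(P);f(Q))\le\gamma+\sqrt{(\Delta+\gamma)/2}$.
\end{fact}

\section{Lower bound for the label game}\label{sec:label}

We first study an idealized game whose actions contain entire labels.

\begin{definition}[Path system]
A \emph{path system} consists of a finite set $\cC$ of \emph{labels}, a directed graph on a set $\cV\subset\cC$ of \emph{vertices}, a vertex $o$ with no predecessor, and a label $\star\notin\cV$. All in-degrees and out-degrees are at most one, no vertex is isolated, and every cycle has length at least $7$. A \emph{solution} is a vertex other than $o$ that lacks a predecessor or a successor.
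\end{definition}

For a vertex $c$ and an integer $j$, let $c^{(j)}$ be the vertex $j$ steps after $c$, or the blank symbol $\bot$ if there is none. Given a path system and $T\ge2$, we construct a three-player zero-sum \emph{label game} with payoffs $u_i\in[-4,4]$. Its actions are called \emph{tables}, and certain positions in a table are called \emph{centers}. Below, $\delta>0$ is the absolute constant of Lemma~\ref{lem:gadget} and $\rho=\delta/200$.

\begin{theorem}\label{thm:label}
Let $\mu$ have rank at most $T$ in the label game, and suppose that no table in its support has a solution as a center. Then there are tables $\xi_1,\xi_2,\xi_3$ with
\[
\sum_{i\in[3]}u_i(\xi_i,\mu_{-i})\ge\delta-72\rho .
\]
\end{theorem}

\subsection{Construction}

A \emph{slot} holds a label or is blank. Two slots \emph{match} if they hold the same label; a blank slot matches nothing. We write $\one[v=c]$ for the indicator of a match.

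\paragraph{Gadget}
The gadget is a two-player game. Let $\zeta$ be a small constant with $1/\zeta$ an integer, and let $\cK=\{-2,-1,0,1,2,\star,o\}$.

The second player's action is a \emph{choice}, which is one slot $v$. The first player's action is a \emph{report} $r$. It consists of slots $(c_k)_{k\in\cK}$, weights $w_k\in\{0,\zeta,\dots,1\}$ for $k\in\cK$, and a binary flag. We always require $c_\star=\star$ and $c_o=o$. The slot $c_0$ is the \emph{center}. If it is not blank, we require that $c_0$ is a vertex, that $c_j=c_0^{(j)}$ for $|j|\le2$, and that the flag is raised exactly when $c_0$ has no predecessor.

The weights and the flag determine a probability vector $f$ on $\cK$, the \emph{target} of the report. Call the report \emph{locked} if $w_0\ge0.36$ and $w_{-1}+w_0+w_1\ge0.75$.
\begin{itemize}
\item If the report is not locked, $f$ is the point mass on $o$ when $w_\star+w_o\ge0.9$, and on $\star$ otherwise.
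\item If it is locked, let $a=\sum_{j=-2}^2w_j$ and $\sigma=\frac1a\sum_{j=-2}^2jw_j$. If $a\ge0.9$, the report \emph{advances} and $\sigma'=\sigma+0.01$. Otherwise it \emph{retreats} and $\sigma'=\sigma-0.01$. Clip $\sigma'$ to $[-1,1]$, or to $[0,1]$ if the flag is raised. Then $f$ is the distribution on $\{\lfloor\sigma'\rfloor,\lceil\sigma'\rceil\}$ with mean $\sigma'$.
\end{itemize}
The payoffs are
\begin{align*}
g_1(r,v)&=\one[v=c_0]+10^{-3}\sum_{k\in\cK}\bigl(2w_k\one[v=c_k]-w_k^2\bigr),\\
g_2(r,v)&=\sum_{k\in\cK}f_k\one[v=c_k]-\max_{k\in\cK}w_k\one[v=c_k].
\end{align*}
The first player is paid for locating the second player's most likely vertex and measuring the probabilities around it. The second player is paid for following the target.

\paragraph{Rounds and signals}
Set
\[
J=\lceil2^{21}/\rho^2\rceil,\qquad H=\lceil\log(T)/\rho^2\rceil,\qquad B_0=8,\qquad B_{j+1}=8+2JB_j .
\]
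The game has $H$ rounds. In each round, each player $i\in[3]$ makes a \emph{move} with $B_J$ ordered slots. The first eight slots are \emph{active}, and belong to a report $r_i$ and a choice $v_i$. The others are \emph{probes}, and may hold any labels. The round payoffs of players $1$ and $2$ are
\[
g_1(r_1,v_2)-g_1(r_3,v_2)\qquad\text{and}\qquad g_2(r_1,v_2)-g_2(r_1,v_3).
\]
Player $3$, the Kibitzer, receives the negative of their sum. All three payoffs lie in $[-4,4]$.

After the moves are made, nature draws a \emph{scale} $j\in[J]$ uniformly. An active slot is \emph{hit by} another player if it matches one of the first $B_j$ slots of that player's move. It is \emph{published} if it is hit by someone. The \emph{signal} $Z_h$ of round $h$ consists of
\begin{enumerate}
\item an \emph{explicit part}: the scale, all weights and flags, and which active slots are hit by whom;
\item the labels of the published slots.
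\end{enumerate}
Two active slots of different players match exactly when both are published with the same label. Hence the round payoffs are functions of the signal.

\paragraph{Final construction}
Let $C_0$ be the number of possible explicit parts multiplied by $(2B_J)^{24}$. This is an absolute constant. Let
\[
W=\lceil HTC_0^{2H}/\rho\rceil=T^{O(1)}.
\]
A \emph{table} consists of a default move and $W$ entries. An entry consists of a sequence of fewer than $H$ signals and a move. The published labels in the sequence are stored in slots called \emph{keys}. In each round, a player uses the move of her first entry that agrees with the history so far, or the default move if there is none. A blank key agrees with nothing. The payoff $u_i$ is the expected average of the round payoffs.

We will need the following observation: \emph{the game can be run knowing only the data outside the slots, and which slots of different players match.} This is clear for hits and payoffs. To compare a key with a published label, use the published slot itself if it belongs to another player, and otherwise use the first slot that hit it. We call this procedure the \emph{referee}.

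\subsection{Analysis of the gadget}

For a distribution $p$ on reports and a distribution $q$ on choices, let
\[
\Reg(p,q)=\Bigl(\max_r g_1(r,q)-g_1(p,q)\Bigr)+\Bigl(\max_v g_2(p,v)-g_2(p,q)\Bigr).
\]

\begin{lemma}\label{lem:gadget}
Let $\zeta$ be a sufficiently small absolute constant and $\delta=10^{-3}\zeta^3$. If no report in the support of $p$ has a solution as its center, then $\Reg(p,q)\ge\delta$ for every $q$.
\end{lemma}

\begin{proof}
Suppose $\Reg(p,q)<\delta$. Call $q(c)$ the \emph{mass} of the label $c$, and count the mass of a blank slot as zero. Let $q^*$ be the largest mass of a vertex. We write $\approx$ for equality up to $O(\sqrt\zeta)$, with an absolute hidden constant.

\emph{Step 1: most reports are accurate.} We have
\[
g_1(r,q)=q(c_0)+10^{-3}\sum_kq(c_k)^2-10^{-3}\sum_k(w_k-q(c_k))^2 .
\]
Call a report in the support of $p$ \emph{good} if its payoff is within $10^{-3}\zeta^2$ of the maximum. By Markov's inequality, a report is good with probability at least $1-\zeta$. Compare a good report with two others: the report with the same slots and optimally rounded weights, and the report with zero weights centered at a heaviest vertex. This gives
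\begin{equation}\label{eq:good}
|w_k-q(c_k)|\le2\zeta\quad\text{for all }k,\qquad q(c_0)\ge q^*-0.008 .
\end{equation}

\emph{Step 2: $q$ is close to the average target.} Suppose some good report is locked. Its center has mass at least $0.35$, and its slots $-1,0,1$ have total mass at least $0.74$. By \eqref{eq:good}, every good report then has a center of mass at least $0.34$. So every good center is among those three vertices, and there are at most two good centers, which are adjacent. Let $S$ be the set of vertices within distance one of a good center. If no good report is locked, let $S=\emptyset$.

In both cases, every good report lists all labels of $S^+=S\cup\{\star,o\}$. Its target is supported on slots holding labels of $S^+$, because its center is not a solution. Let $F$ be the distribution on $S^+$ obtained by averaging the targets of good reports according to $p$, and put $D(v)=F(v)-q(v)$ for $v\in S^+$. Then $g_2(p,v)=D(v)\pm O(\zeta)$ for $v\in S^+$, and $g_2(p,v)\le O(\zeta)$ for all other $v$. Hence
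\begin{align*}
g_2(p,q)&\le\sum_{v\in S^+}q(v)D(v)+O(\zeta)
=\sum_{v\in S^+}F(v)D(v)-\|D\|_2^2+O(\zeta)\\
&\le\max_vg_2(p,v)-\|D\|_2^2+O(\zeta).
\end{align*}
Thus $\|D\|_2^2=O(\zeta)$. Since $|S^+|\le6$, the distributions $q$ and $F$ are within $O(\sqrt\zeta)$ in total variation.

\emph{Step 3: this is impossible.} If no good report is locked, then $q(\star)+q(o)\approx1$, so all good reports target $o$. Then $q(o)\approx1$, and by \eqref{eq:good} all good reports are locked, a contradiction.

So some good report is locked. If an unlocked good report targets $o$, then $q(\star)+q(o)\ge0.89$, and the locked center must be $o$. Hence $F$ is supported on $S\cup\{\star\}$. Give the vertices of $S$ consecutive integer positions. Let $\bar a=q(S)\ge0.74$, and let $\bar\sigma$ be the mean position of $q$ conditioned on $S$. Let $\sigma_0$ be the position of $o$ if $o\in S$, and $-\infty$ otherwise. By Step 2,
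\begin{equation}\label{eq:mean}
\text{the mean position of $F$ conditioned on $S$ is }\approx\bar\sigma .
\end{equation}

Consider a good locked report. It has $a\approx\bar a$, and the position of its center plus $\sigma$ is $\approx\bar\sigma$. Let $m_0,m_1,m_2$ be the total masses at distance $0,1,2$ from its center. Since $m_0\ge0.35$ and $m_2\le0.26$, we have $m_1+2m_2\le0.95(m_0+m_1+m_2)$. So $|\sigma|\le0.96$, and no clipping occurs at $\pm1$. The mean position of its target is therefore $\approx\bar\sigma+0.01$ if it advances, and $\approx\max(\bar\sigma-0.01,\sigma_0)$ if it retreats.

\emph{Case 1: some good report advances.} Then $\bar a\ge0.89$. No unlocked good report targets $o$: otherwise $q(o)\ge0.89-0.11$, and that report would be locked by \eqref{eq:good}. So every good target inside $S$ has mean position within $0.02$ of $\bar\sigma$, and puts weight at least $0.98$ on the positions $\lfloor\bar\sigma\rfloor,\lceil\bar\sigma\rceil$. These positions therefore have total mass at least $0.86$, and $q^*\ge0.43$. By \eqref{eq:good}, every good report is centered at one of them and is locked. Then no good report targets $\star$, so $\bar a\approx1$, and all good reports advance. This contradicts \eqref{eq:mean}.

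\emph{Case 2: all good locked reports retreat.} Every good target inside $S$ has mean position at most $\max(\bar\sigma-0.01,\sigma_0)+O(\sqrt\zeta)$. By \eqref{eq:mean}, $o\in S$ and $\bar\sigma\approx\sigma_0$. As $o$ is the first vertex of $S$, we get $q(o)\approx\bar a$, and so $q(\star)+q(o)\approx1$. Then no good report targets $\star$, so $\bar a\approx1$, and the locked good reports advance. This is again a contradiction.
\end{proof}

\subsection{Analysis of deviations}

Fix $\mu$ of rank at most $T$ and a player $i$. Let $(X,Y)\sim\mu_{-i}$ be the tables of her two opponents. Algorithm~\ref{alg:dev} defines a deterministic strategy for her, which for now need not fit in a table. The definition is by induction on $h$: the conditional law in Line~\ref{line:cond} depends only on her earlier moves.

\begin{algorithm}[ht]
\caption{Move of player $i$ after the history $Z_{<h}$ (used only in the analysis)}\label{alg:dev}
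\begin{algorithmic}[1]
\State Let $P$ be the law of $(X,Y)$ given $Z_{<h}$, and let $Q$ be the product of its marginals.\label{line:cond}
\State Choose a report and a choice that maximize her expected round payoff under $Q$.
\State For $0\le j\le J$, let $\cH_j$ be the set of labels $c$ such that, for at least one opponent, $c$ is among the first $B_j$ slots of that opponent's move with $P$-probability at least $1/J$.
\State As probes, list $\cH_0$, then $\cH_1\setminus\cH_0$, and so on up to $\cH_{J-1}\setminus\cH_{J-2}$. Leave the rest blank.
\end{algorithmic}
\end{algorithm}

The sets $\cH_j$ are nested and $|\cH_j|\le2JB_j$. So the probes fit, and for each $j\in[J]$ her first $B_j$ slots contain $\cH_{j-1}$.

Let $P_h$ be the law of $Z_h$ given $Z_{<h}$. Let $Q_h$ be the law that $Z_h$ would have if the opponents' tables were drawn from $Q$. We show that these are usually close.

\begin{lemma}[Decorrelation]\label{lem:decor}
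$\frac1H\sum_{h\in[H]}\E[\TV(P_h;Q_h)]\le2\rho$.
\end{lemma}

\begin{proof}
Fix a history $Z_{<h}$ and a scale $j$. Then $Z_h$ is a function of $(X,Y)$. Let $\Lambda$ be the set of labels in the first $B_j$ slots of player $i$. For a possible signal $z$, let $R_z$ be the set of pairs of tables whose moves satisfy the following conditions.
\begin{enumerate}
\item The weights and flags are those in $z$.
\item Each slot published in $z$ holds the stated label, and is hit by exactly the stated players.
\item Each active slot of player $i$ that is unpublished in $z$ is hit by neither opponent.
\item No active slot of an opponent that is unpublished in $z$ holds a label of $\Lambda$.
\end{enumerate}
The labels in conditions 2 and 3 are fixed by $z$ and the move of player $i$. So each condition is a conjunction of statements about $X$ alone or about $Y$ alone. Hence $R_z$ is a rectangle, and it contains every pair that produces $z$.

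Call an active slot of an opponent \emph{stray} if it is hit by the other opponent but its label is not in $\Lambda$. If a pair lies in $R_z$, then $z$ is obtained from the true signal of that pair by marking some stray slots as unpublished. So a pair with no stray slot lies in exactly one rectangle, and any pair lies in at most $2^{16}$. Therefore
\[
\gamma_j:=\sum_zQ(R_z)-1\le2^{16}\,Q(\text{some slot is stray at scale }j).
\]

Under $Q$, condition on one opponent's table, and consider an active slot of that opponent with label $c$. If $c\in\cH_{j-1}$, the slot is not stray at scale $j$. If $c\notin\cH_j$, it is stray with probability less than $1/J$, by independence. The remaining case $c\in\cH_j\setminus\cH_{j-1}$ occurs for at most one $j$. So for uniform $j$, the slot is stray with probability at most $2/J$. The opponents have $16$ active slots, and hence $\E_j[\gamma_j]\le2^{21}/J\le\rho^2$.

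Now apply Fact~\ref{fact:rect} for each round, history and scale. The scale is independent of $(X,Y)$ and is part of $Z_h$. So the expectation of $\Delta$ in round $h$ is
\[
I(X;Y\mid Z_{<h})-I(X;Y\mid Z_{\le h}).
\]
These differences sum to at most $I(X;Y)$. This is at most $\log T$, since $X$ and $Y$ are independent given the component $t\in[T]$. By Jensen's inequality, the quantity in the lemma is at most
\[
\rho^2+\sqrt{\bigl(\log(T)/H+\rho^2\bigr)/2}\le2\rho.\qedhere
\]
\end{proof}

Next we show that the strategy can be stored in a table at little cost.

\begin{lemma}[Few histories]\label{lem:few}
There is a table $\xi_i$ whose payoff against $\mu_{-i}$ is at least that of Algorithm~\ref{alg:dev} minus $8\rho$.
\end{lemma}

\begin{proof}
A published label occurs in the moves of two players. So for each opponent, it occurs in the move of that opponent or in the move of player $i$. Call a complete history $z$ \emph{compatible} with an opponent's table if this holds in every round, where the two moves are those prescribed after the corresponding prefix of $z$. A table is compatible with at most $C_0^H$ histories.

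Fix a component $t$. Let $\pi(z)$ and $\pi'(z)$ be the probabilities in this component that $z$ is compatible with $X$ and with $Y$, respectively. Each of $\pi,\pi'$ sums to at most $C_0^H$. By independence, $z$ occurs with probability at most $\pi(z)\pi'(z)$. At most $C_0^{2H}/\rho$ histories have $\pi(z)\ge\rho C_0^{-H}$. The others have total probability at most $\rho C_0^{-H}\sum_z\pi'(z)\le\rho$.

Collect the former histories over all $t$. They have at most $W$ proper prefixes. Let $\xi_i$ store each prefix together with the move of Algorithm~\ref{alg:dev}. With probability at least $1-\rho$, the two strategies produce the same play, and payoffs lie in $[-4,4]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:label}]
Consider the expected round payoff of Algorithm~\ref{alg:dev} under $Q$. If $i=1$, then $r_3$ and $v_2$ are independent under $Q$, and $r_1$ is a best response to $v_2$. So the payoff is nonnegative. The same holds for $i=2$, since $r_1$ and $v_3$ are then independent. If $i=3$, the payoff is $\Reg(p,q)$, where $p$ and $q$ are the conditional laws of $r_1$ and $v_2$. This is at least $\delta$ by Lemma~\ref{lem:gadget}.

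Round payoffs are functions of the signal and lie in $[-4,4]$. By Lemma~\ref{lem:decor}, passing from $Q$ to the true law costs each player at most $16\rho$ on average. Lemma~\ref{lem:few} costs another $8\rho$. Summing over the three players proves the theorem.
\end{proof}

\section{Lower bound for normal-form game}\label{sec:normal}

We will deduce Theorem~\ref{thm:main} from the following unconditional reduction.

\begin{theorem}\label{thm:formal}
There are absolute constants $\eps,C>0$ with the following property. Given an \textsc{End-of-Line} instance of size $s\ge2$ and an integer $T\ge2$, one can construct a three-player constant-sum game with $n$ actions per player, where
\[
\log n\le s^{2/3}(T\log(2s))^C,
\]
in time polynomial in $n$. From any $\eps$-CCE of rank at most $T$, a solution of the instance can be computed in time polynomial in $n$ and the length of the representation of the CCE.
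\end{theorem}

\subsection{Construction}

\paragraph{Labels}
Let $\F$ be a prime field and $d<|\F|$. The labels are the symmetric polynomials $c(x,y,z)$ over $\F$ of degree less than $d$ in each variable. By interpolation, a label is the same as an array of values $c(p)$, indexed by the nondecreasing triples $p\in[d]^3$. We call these triples \emph{cells}. An equation in the cells is \emph{separable} if it has the form
\[
\sum_p\bigl(\alpha_pc(p)+\beta_pc(p)^2\bigr)=\kappa .
\]
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Local \textsc{End-of-Line}]\label{lem:local}
Given an instance of size $s$, there is $d=\Theta(s^{1/3})$, $d\ge2$, such that over every prime field of size at least a sufficiently large multiple of $s$, the labels carry a path system with the following properties.
\begin{enumerate}
\item Every solution of the path system yields a solution of the instance.
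\item One cell is the \emph{clock}. For each clock value there are at most $d^3$ separable equations, such that a label with that clock value is a vertex if and only if it satisfies them.
\item The clock value determines $O(1)$ further cells. The contents of these cells and of the clock form the \emph{header}. For a vertex $c$ and $|j|\le2$, the header determines whether $c^{(j)}$ exists and, if so, the difference $c^{(j)}-c$.
\end{enumerate}
All of these objects are computable in time polynomial in $s$ and $\log|\F|$.
\end{lemma}

Consider the label game of this path system. Fix a layout in which every table has exactly $N=O(WH)=T^{O(1)}$ slots. Set
\[
\eta=\Bigl(\frac{\rho}{160N^2}\Bigr)^2,\qquad\theta=\frac{\eta^3}{d^2},\qquad L=\lceil3T/\theta\rceil .
\]
Let $\F$ be the smallest prime field that is large enough for Lemma~\ref{lem:local} and satisfies $|\F|\ge16L/\rho$. In particular $1/|\F|\le\theta$.

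\paragraph{Views}
A \emph{view} is a pair $(a,f)$, where $a\in\F$ is its \emph{plane} and $f(y,z)$ is a symmetric polynomial of degree less than $d$ in each variable. It is a view \emph{of $c$} if $f=c(a,\cdot,\cdot)$. Two distinct labels have the same view on fewer than $d$ planes.

Views $(a,f)$ and $(b,g)$ are \emph{adjacent} if they are equal, or if $a\ne b$ and $f(b,\cdot)=g(a,\cdot)$. Any two views of the same label are adjacent.

\paragraph{Certificates}
Given a claimed header and $b\in\F$, we form $d+O(1)$ separable equations, called the \emph{checks}. First, for each entry of the header, a check states that the cell has the claimed content. Second, we split the equations of Lemma~\ref{lem:local} for the claimed clock value into $d$ groups of size $d^2$, padding with trivial equations. Each group $E_0,\dots,E_{d^2-1}$ contributes the check $\sum_eb^eE_e$. The checks have three properties.
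\begin{itemize}
\item A vertex satisfies the checks for its own header, for every $b$.
\item If a label satisfies the checks, then the claimed header is its own.
\item A label that is not a vertex satisfies the checks for its own header for fewer than $d^2$ values of $b$.
\end{itemize}

By interpolating its coefficients, each check can be written as $\sum_{x\in[d]}\phi(x)=\kappa$, where
\[
\phi(x)=\sum_{y,z\in[d]}\bigl(\alpha_{yz}(x)\,c(x,y,z)+\beta_{yz}(x)\,c(x,y,z)^2\bigr)
\]
and the polynomials $\alpha_{yz},\beta_{yz}$ have degree less than $d$ and do not depend on $c$. The polynomial $\phi$ has degree less than $3d$, and $\phi(a)$ can be computed from the view of $c$ at $a$. Call the list of these polynomials, one per check, the \emph{honest list} of $c$.

A \emph{certificate} is any list of polynomials of degree less than $3d$, one per check, whose sums over $[d]$ are the required constants $\kappa$. So the honest list of $c$ is a certificate exactly when $c$ satisfies the checks. A view $(a,f)$ \emph{accepts} a certificate if the values of the certificate at $a$ equal those computed from the view.

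\paragraph{Final construction}
An action consists of a plane $a\in\F$, a list $D$ of $L$ planes, and a table in which every nonblank slot holds a view on the plane $a$ in place of a label. We impose two requirements.
\begin{itemize}
\item The slots $\star$ and $o$ of every report hold the views of $\star$ and $o$.
\item Every nonblank center comes with a claimed header and a certificate for the checks with $b=a$. The slots $j=\pm1,\pm2$ and the flag of its report are those prescribed by the header. That is, slot $j$ is blank if the header says that $c^{(j)}$ does not exist, and otherwise holds the view in the center plus the view of the prescribed difference.
\end{itemize}

Two slots of different players \emph{pass the test} if they hold adjacent views and, whenever one of them is a center, its certificate is accepted by the view in the other. We run the referee of the label game, treating two slots as matching when they pass the test. The payoff $U_i$ is the referee's payoff plus
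\begin{equation}\label{eq:hide}
8\sum_{i'\ne i}\bigl(\one[a_{i'}\in D_i]-\one[a_i\in D_{i'}]\bigr).
\end{equation}
The game is zero-sum with payoffs in $[-20,20]$. We rescale it at the end.

An action can be written with
\[
k=O\bigl((Nd^2+L)\log|\F|\bigr)=s^{2/3}(T\log(2s))^{O(1)}
\]
bits. We take all $k$-bit strings as actions, reading malformed strings as one fixed action, so that $n=2^k$. Each payoff is an average over $J^H=T^{O(1)}$ sequences of scales. Hence the payoff tables can be computed in time polynomial in $n$.

\subsection{Analysis of the encoding}

The following version of the Raz--Safra test \cite{RS97} is proved in Appendix~\ref{app}.

\begin{lemma}[Decoding]\label{lem:decode}
Let $\nu$ be a measure on views, of total mass at most one, that gives each plane mass at most $\theta$. In time polynomial in the description of $\nu$, one can compute a set $\cL$ of at most $1/\eta$ labels and a map $\lambda$ from views to $\cL\cup\{\bot\}$ with the following properties.
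\begin{enumerate}
\item If $\lambda(v)=c\ne\bot$, then $v$ is a view of $c$.
\item The adjacent pairs $(v,v')$ that do not satisfy $\lambda(v)=\lambda(v')\ne\bot$ have $\nu\otimes\nu$-measure at most $4\eta$.
\item For every label $c$, the views $v$ of $c$ with $\lambda(v)\ne c$ have $\nu$-measure at most $3\sqrt\eta$.
\end{enumerate}
\end{lemma}

Fix $\mu=\sum_t\omega_t\,p_1^t\otimes p_2^t\otimes p_3^t$. Call a plane \emph{crowded} if some $p_i^t$ chooses it with probability greater than $\theta$. There are at most $L$ crowded planes.

For each $t$, define a measure $\nu_t$ as follows. Choose a uniform player $i$, an action from $p_i^t$, and a uniform slot. Output the view in that slot, unless the slot is blank or the plane is crowded. Let $\cL_t$ and $\lambda_t$ be given by Lemma~\ref{lem:decode} for $\nu_t$.

We \emph{decode} an action in component $t$ into a table of the label game. All data outside the slots are kept, and blank slots stay blank. The other slots receive labels as follows.
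\begin{enumerate}
\item A center with view $v$ receives $c=\lambda_t(v)$ if $c$ is a vertex and the attached certificate is the honest list of $c$. In that case the slots $j=\pm1,\pm2$ of its report receive $c^{(j)}$. Otherwise the center becomes blank.
\item The slots $\star$ and $o$ receive $\star$ and $o$.
\item Every remaining slot with view $v$ receives $\lambda_t(v)$.
\end{enumerate}
When a center receives a label $c$, that label satisfies the checks, so the claimed header is correct. Hence the decoded table is legal, and every slot that receives a label holds a view of that label. Decoding each action in each component gives a distribution $\tilde\mu$ of rank at most $T$ in the label game.

For a table $\xi$ of the label game, let $\hat\xi$ be the following mixed strategy. Choose a uniform plane, replace each label by its view, attach true headers and honest lists to the nonblank centers, and let $D$ contain all crowded planes.

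\begin{lemma}[Simulation]\label{lem:sim}
For every player $i$ and every table $\xi$,
\[
U_i(\hat\xi,\mu_{-i})\ge u_i(\xi,\tilde\mu_{-i})-9\rho .
\]
\end{lemma}

\begin{proof}
Fix a component $t$. Give the slots of player $i$ their labels in $\xi$, and give the opponents' slots their decoded labels. If two slots of different players have the same label, then they pass the test. We show that the converse rarely fails.

Let $\cL^+$ consist of $\cL_t$, the labels $\star$ and $o$, and all vertices within distance two of a vertex in $\cL_t$. Then $|\cL^+|\le7/\eta$. Call a plane $b$ \emph{bad} if two labels of $\cL^+$ have the same view on it, or if some label of $\cL_t$ that is not a vertex satisfies the checks for its own header and $b$. There are at most $50d^2/\eta^2$ bad planes.

Consider the following five events. Each stated probability bounds the intersection of the event with the event that neither opponent's plane is crowded.
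\begin{enumerate}
\item An opponent's plane is bad. The probability is at most $2\theta\cdot50d^2/\eta^2=100\eta$.

\item Slots of the two opponents hold adjacent views $v,v'$ that do not satisfy $\lambda_t(v)=\lambda_t(v')\ne\bot$. The opponents are independent, and the laws of all the slots, restricted to uncrowded planes, sum to $3N\nu_t$. By Lemma~\ref{lem:decode}, the probability is at most $(3N)^2\cdot4\eta$.

\item A slot of player $i$ with label $c$ holds a view adjacent to an opponent's view that is not a view of $c$. For each pair of slots, this happens for fewer than $d$ planes of player $i$. The probability is at most $2N^2d/|\F|\le2N^2\eta$.

\item An opponent holds a view $v$ of a label $c$ occurring in $\xi$, and $\lambda_t(v)\ne c$. By Lemma~\ref{lem:decode}, the probability is at most $N\cdot3N\cdot3\sqrt\eta$.

\item An opponent has a center with view $v$ and $\lambda_t(v)=c\ne\bot$, whose certificate differs from the honest list of $c$ but agrees with it at the plane of another player. Two different lists agree at fewer than $3d$ points, and the other player's plane is independent. The probability is at most $2N\cdot2\cdot3d\theta\le12N\eta$.
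\end{enumerate}
These bounds sum to at most $160N^2\sqrt\eta=\rho$.

Suppose that neither opponent's plane is crowded and none of the five events occurs. Take two slots that pass the test. By excluding events 2, 3 and 4, both hold views of one label $c$. Moreover, $\lambda_t$ assigns $c$ to each of the two views that belongs to an opponent, and if one slot belongs to player $i$, its label is $c$.

It remains to see that an opponent's slot in the pair is decoded as $c$. This is immediate if it is decoded by rule 3. If it is the slot $\star$ or $o$, or a slot $j\ne0$ labeled by rule 1, then it holds a view of its decoded label, which lies in $\cL^+$. Since its plane is not bad, that label is $c$. If it is a center, its certificate was accepted by a view of $c$. By excluding event 5, the certificate is the honest list of $c$. So $c$ satisfies the checks, and since the plane is not bad, $c$ is a vertex. The center is therefore decoded as $c$.

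In this case, then, the tests coincide with the matches, and the referee computes the same payoffs in both games. In any other case, the two payoffs differ by at most $8$. If an opponent's plane is crowded, player $i$ recovers this amount from \eqref{eq:hide}. The five events cost her at most $8\rho$ in expectation. Finally, her own plane is uniform, so her expected payment in \eqref{eq:hide} is at most $16L/|\F|\le\rho$. Averaging over $t$ completes the proof.
\end{proof}

\subsection{Reduction}

\begin{algorithm}[ht]
\caption{Reduction}\label{alg:red}
\begin{algorithmic}[1]
\State \textbf{Input:} a distribution $\mu$ of rank at most $T$
\For{$t=1,\dots,T$}
\State Compute $\nu_t$, and compute $\cL_t$ by Lemma~\ref{lem:decode}
\If{some label in $\cL_t$ is a solution of the path system}
\State \Return the corresponding solution of \textsc{End-of-Line}
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

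\begin{lemma}\label{lem:red}
If no player can gain more than $\delta/6$ by a fixed deviation from $\mu$, then Algorithm~\ref{alg:red} returns a solution.
\end{lemma}

\begin{proof}
Suppose it does not. Every nonblank center in the support of $\tilde\mu$ belongs to some $\cL_t$, so none is a solution. Theorem~\ref{thm:label} and Lemma~\ref{lem:sim} give tables $\xi_1,\xi_2,\xi_3$ with
\[
\sum_{i\in[3]}U_i(\hat\xi_i,\mu_{-i})\ge\delta-72\rho-27\rho>\delta/2 .
\]
The game is zero-sum, so $\sum_iU_i(\mu)=0$. Some player therefore gains more than $\delta/6$ from $\hat\xi_i$, and hence from some action in its support. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Replace each payoff $U_i$ by $(U_i+20)/40$ and take $\eps=\delta/240$. The size of the game was bounded in the construction. Each $\nu_t$ is supported on at most $3nN$ views, so Algorithm~\ref{alg:red} runs in polynomial time. It is correct by Lemma~\ref{lem:red}.
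\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\alpha>0$ such that $\beta=(2/3+2\alpha)(3/2-\gamma)<1$, and let $c=\alpha/C$. Apply Theorem~\ref{thm:formal} with $T=\lceil s^{c}\rceil$. For large $s$ we have $\log n\le s^{2/3+2\alpha}\le s$, and so $(\log n)^c\le T$. An algorithm as in the statement would find an $\eps$-CCE of rank at most $T$ in time
\[
\exp\bigl((\log n)^{3/2-\gamma}\bigr)\le\exp(s^{\beta}).
\]
We would then solve \textsc{End-of-Line} in time $2^{O(s^\beta)}$, contradicting the hypothesis. The statement about dynamics follows because $T$ iterations give a distribution of rank at most $T$.
\end{proof}

\appendix
\section{Missing proofs}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:rect}]
Write $P(z)=\Pr[Z=z]$. Since $f^{-1}(z)\subseteq R_z$,
\[
I(X;Y)=\KL(P\,\|\,Q)=\sum_zP(z)\Bigl(\log\frac{P(z)}{Q(R_z)}+\KL\bigl(P(\cdot\mid Z=z)\,\|\,Q(\cdot\mid R_z)\bigr)\Bigr).
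\]
The distribution $Q(\cdot\mid R_z)$ is a product, so the last relative entropy is at least $I(X;Y\mid Z=z)$. Let $\tilde Q(z)=Q(R_z)/(1+\gamma)$, which is a probability distribution. By Pinsker's inequality,
\[
\Delta\ge\KL(f(P)\,\|\,\tilde Q)-\log(1+\gamma)\ge2\,\TV(f(P);\tilde Q)^2-\gamma .
\]
Also $\tilde Q\ge f(Q)/(1+\gamma)$ pointwise, so $\TV(\tilde Q;f(Q))\le\gamma$. The triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Take a NAND circuit of size $O(s)$ that, on input $u$, computes $\mathsf S(u)$, $\mathsf P(u)$ and three bits. The bits state that $u$ has an outgoing edge, that it has an incoming edge, and that it has at least one of the two. Replace each gate with inputs $x,x'$ by two steps over $\F$: first $y=x+x'$, and then $1-y(y-1)/2$. We obtain a program with $m=O(s)$ values, $m\ge2$. Its first $\ell$ values are the input bits, and each later value is determined from at most two earlier ones by a separable equation. Let $\tab(u)\in\F^m$ list these values.

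Choose $d=\Theta(s^{1/3})$ so that there are at least $2m+1$ cells. Use one cell as the clock and $2m$ cells as two tapes of length $m$. All other cells are zero in every vertex. For each string $u$ with at least one edge, there is a vertex with clock $0$ and tapes $(\tab(u),0)$. Each edge $u\to v$ is replaced by a path of $4m$ steps, in four phases:
\[
(\tab(u),0)\to(\tab(u),\tab(v))\to(0,\tab(v))\to(\tab(v),\tab(v))\to(\tab(v),0).
\]
Each step increases the clock by one modulo $4m$, and writes or erases one tape cell. We write from left to right and erase from right to left. Let $o$ be the vertex with clock $0$ for $u=0^\ell$, and let $\star$ be any label with clock $-1$.

At each nonzero clock value, one tape holds a complete list $\tab(u)$ or $\tab(v)$, which identifies the edge. So the paths are internally disjoint and we have a path system. Its solutions are the vertices with clock $0$ whose strings solve the instance. This proves property 1.

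For property 2, fix a clock value in $\{0,\dots,4m-1\}$. The complete tape is described by the equations $x^2=x$ for the input cells and the program equations for the other cells. One further equation requires the appropriate bit to equal $1$: the outgoing bit in the first phase, the incoming bit in the later phases, and their disjunction at clock $0$. The other tape holds a prefix of known length of some list $\tab(u')$, followed by zeros. Here $u'$ is stored in known cells of the complete tape, being the successor, the predecessor or the input recorded there. So this tape is described by copy equations, program equations and equations $x=0$. In total there are at most $\binom{d+2}{3}+1\le d^3$ separable equations. For any other clock value we use the equation $0=1$.

For property 3, a step forward or backward changes the clock and one tape cell. The new content is zero, or is a function of at most two other cells, and all these addresses depend only on the clock. The step exists unless the clock is $0$ and the corresponding edge bit is $0$. So two steps in either direction, and the differences that they make, are determined by the clock and $O(1)$ cells whose addresses depend only on the clock.
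\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
\emph{Nonadjacent views have few common neighbors.} Let $(a,f)$ and $(b,g)$ be nonadjacent, and let $(w,h)$ be adjacent to both, with $w\notin\{a,b\}$. If $a\ne b$, symmetry gives
\[
f(b,w)=f(w,b)=h(a,b)=h(b,a)=g(w,a)=g(a,w).
\]
As $f(b,\cdot)\ne g(a,\cdot)$, this holds for fewer than $d$ values of $w$. If $a=b$, then $f(w,\cdot)=g(w,\cdot)$, which again holds for fewer than $d$ values of $w$. So the common neighbors lie on at most $d+1$ planes, and have measure at most $(d+1)\theta\le\eta^2$.

\emph{Partition into cliques.} Start with the support of $\nu$ as a single part. While some part $A$ is not a clique, choose $v\in A$ that is not adjacent to all of $A$. Let $A_v$ be the set of views in $A$ adjacent to $v$, which includes $v$.
\begin{itemize}
\item If $\nu(A_v)<\eta$, split $A$ into $\{v\}$ and the rest. The adjacent ordered pairs that become separated have measure at most $2\eta\,\nu(v)$. Over the whole process this totals at most $2\eta$.
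\item Otherwise, split $A$ into $A_v$ and $A\setminus A_v$. Each view in $A\setminus A_v$ is nonadjacent to $v$, so its neighbors in $A_v$ have measure at most $\eta^2$. The adjacent ordered pairs that become separated have measure at most
\[
2\eta^2\,\nu(A\setminus A_v)\le\eta\cdot2\,\nu(A_v)\,\nu(A\setminus A_v).
\]
This is $\eta$ times the measure of all ordered pairs separated by the split. Over the whole process it totals at most $\eta$.
\end{itemize}
The number of splits is less than the size of the support. At the end, every part is a clique. The pairs inside parts of measure less than $\eta$ have total measure at most $\eta$.

\emph{Large cliques are labels.} There are at most $1/\eta$ parts of measure at least $\eta$. Distinct views in a clique have distinct planes, so such a part has at least $\eta/\theta\ge d$ views. Choose $d$ of them, $(a_1,f_1),\dots,(a_d,f_d)$, and interpolate a polynomial $c$ with $c(a_i,\cdot,\cdot)=f_i$ and degree less than $d$ in each variable. It is symmetric in its last two variables. Also,
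\[
c(a_i,a_j,\cdot)=f_i(a_j,\cdot)=f_j(a_i,\cdot)=c(a_j,a_i,\cdot)\qquad\text{for all }i,j,
\]
so it is symmetric in its first two variables, and is a label. Any other view $(a,f)$ in the part satisfies $f(a_i,\cdot)=f_i(a,\cdot)=c(a,a_i,\cdot)$ for all $i$, so it is a view of $c$.

Put $c$ in $\cL$, and let $\lambda$ equal $c$ on this part. Let $\lambda=\bot$ on all views outside the large parts. This proves property 1, and the bounds $2\eta+\eta+\eta$ above prove property 2.

For property 3, let $A$ be the set of views $v$ of $c$ with $\lambda(v)\ne c$. All pairs in $A$ are adjacent. For each label $c'\ne c$, the views in $A$ that $\lambda$ maps to $c'$ lie on fewer than $d$ planes, and so have measure at most $d\theta\le\eta$. Hence the pairs in $A$ that share a label under $\lambda$ have measure at most $\eta$. By property 2, $\nu(A)^2\le5\eta$, and so $\nu(A)\le3\sqrt\eta$.
\end{proof}

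\end{document}
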